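\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\Cn}{\mathbb C^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cont}{\mathcal C}
\newcommand{\hol}{\mathcal O}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Bedford--Gaveau theorem for $n$-spheres in $\Cn$}
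\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the global Bishop problem for a class of $n$-spheres in $\Cn$ that need not be close to the round one. Let $S$ be the graph of an $\R^{n-1}$-valued map over the boundary of a convex domain $\Om\subset\C\times\R^{n-1}$. We impose one condition on the directions of the chords of $S$. Over a strongly convex domain, it holds for all $\cont^2$ data when $n=2$, and it admits arbitrarily large data for every $n$. Under this condition, the polynomially convex hull of $S$ is a Lipschitz graph over $\overline\Om$ laminated by complex curves, whatever the CR singularities of $S$. If $\Om$ is strongly convex and $S$ is smooth with only elliptic CR singularities, then the hull is smooth up to its boundary, is foliated by disks, and is the envelope of holomorphy of $S$, as conjectured by Huang. The condition is met by all data of slope less than $1$, and for $n\geq3$ the constant $1$ cannot be increased.
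\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}
A compact set $E\subset\Cn$ has two classical hulls. Its \emph{polynomially convex hull} $\widehat E$ consists of the points $p$ such that $|P(p)|\leq\max_E|P|$ for every polynomial $P$. Its \emph{envelope of holomorphy} $\widetilde E$ is the spectrum of the algebra $\hol(E)$ of holomorphic germs along $E$. The two agree if the restriction map $\hol(\widehat E)\to\hol(E)$ is bijective. For a closed $n$-manifold $S\subset\Cn$, the \emph{Bishop problem} asks when these hulls solve a Plateau problem for $S$. The expected solution is an $(n+1)$-manifold with boundary $S$ that is Levi-flat, i.e., foliated by complex curves.

Bishop (\cite{Bi65}) found such curves, in the form of small attached disks, near every elliptic CR singularity. By the work of Kenig--Webster (\cite{KW84}) and Huang (\cite{Hu98}), they fill a manifold that is smooth up to $S$. The global theory began in $\C^2$ with Bedford and Gaveau (\cite{BG83}), who filled spheres that are graphs and have two elliptic points. Bedford--Klingenberg (\cite{BK91}) and Kruzhilin (\cite{Kr91}) allowed hyperbolic points. Shcherbina (\cite{Sh93}) proved that the hull of any continuous graph over the boundary of a strictly convex domain in $\C\times\R$ is a graph made of disks; see \cite{NRS26} for recent work in this direction. Levi-flat graphs of hypersurface type in higher dimensions are treated in \cite{DTZ11}.

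All these global results use that the filling has codimension one, so that one filling can be pushed against another. For an $n$-manifold in $\Cn$ the filling has codimension $n-1$. In this setting, Huang has proposed the following (see \cite[Conjecture 1.1]{GW}).

\begin{conjecture}\label{conj}
Let $S\subset\Cn$, $n\geq 3$, be a smooth closed $n$-manifold in the boundary of a strongly pseudoconvex domain, whose CR singularities are nondegenerate and elliptic. Then $S$ is the boundary of a smooth Levi-flat manifold, and this manifold is $\widetilde S$.
\end{conjecture}

Gupta and Wawrzyniak (\cite{GW}) constructed the filling for $\cont^3$-small perturbations of the unit sphere of $\C\times\R^{n-1}$, building on Alexander's work \cite{Al81}. They identified it with the two hulls for real analytic perturbations with a lower bound on the radius of convergence. We know of no published result for $n\geq3$ that goes beyond small perturbations. Our aim is to prove one.

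Put $m=n-1$, and use coordinates $(z,w)\in\C\times\C^m$ with $w=x+iy$. The \emph{graph} of a map $h$ from a subset of $\C\times\R^m$ to $\R^m$ is the set $\{y=h(z,x)\}$. Let
\[
Q(w)=w_1^2+\cdots+w_m^2,\qquad \cN=\{(0,w):Q(w)\in(-\infty,0]\}.
\]
Thus $(0,x+iy)\in\cN$ exactly when $x\perp y$ and $|y|\geq|x|$. For a compact set $S$, let $\Gamma_S$ be the closure of
\[
\{t(q-p):\ t\in\R,\ p\in S,\ q\in\conv S\},
\]
where $\conv S$ is the ordinary convex hull. We call $S$ \emph{admissible} if $\Gamma_S\cap\cN=\{0\}$. This is a variant of the bounded slope condition of the calculus of variations. We say that $S$ has \emph{slope at most $L$} if $|y|\leq L|x|$ whenever $(0,x+iy)\in\Gamma_S$. A set of slope less than $1$ is admissible.

\begin{theorem}\label{thm_main}
Let $n\geq2$, let $\Om\subset\C\times\R^{n-1}$ be a bounded convex domain, and let $h:\bdy\Om\to\R^{n-1}$ be a continuous map whose graph $S$ is admissible. Then $M=\widehat S$ has the following properties.
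\begin{enumerate}
\item $M$ is the graph of a Lipschitz map $H:\overline\Om\to\R^{n-1}$ that extends $h$.
\item $M\setminus S$ is laminated by complex curves. Precisely, each of its points has a neighborhood in $M$ with a bi-Lipschitz parametrization $(z,t)\mapsto(z,f_t(z))$, $t\in\R^{n-1}$, in which each $f_t$ is holomorphic.
\item $M$ is the only compact topological $(n+1)$-manifold in $\Cn$ with boundary $S$ whose interior is a union of nonconstant analytic disks.
\item There is a $C>0$ such that, for every continuous $h':\bdy\Om\to\R^{n-1}$, the hull of the graph of $h'$ is within Hausdorff distance $C\sup|h'-h|$ of $M$.
\item Suppose that $\Om$ is strongly convex, that $\bdy\Om$ and $h$ are $\cont^\infty$-smooth, and that all CR singularities of $S$ are nondegenerate and elliptic. Then $H\in\cont^\infty(\overline\Om)$. Away from the CR singularities of $S$, $M$ is foliated by embedded analytic disks attached to $S$. Moreover, $M=\widetilde S$.
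\end{enumerate}
\end{theorem}

Part (5) proves Conjecture~\ref{conj} for admissible graphs over strongly convex domains. Parts (1) to (4) make no assumption on the CR singularities. The next result shows how to check the hypothesis.

\begin{prop}\label{prop_crit}
Let $\Om$ be strongly convex with $\cont^2$ boundary, and let $R$ be the largest radius of curvature of $\bdy\Om$. For $h\in\cont^2(\overline\Om;\R^{n-1})$, put $\beta=R\max_{\overline\Om}\max_{|\tau|=1}|D^2h(\tau,\tau)|$. The graph of $h|_{\bdy\Om}$ is admissible in each of these cases:
\begin{enumerate}
\item[(a)] $n=2$;
\item[(b)] $\|D_xh\|+\beta<1$ on $\bdy\Om$;
\item[(c)] $\xi\cdot(D_xh)\xi>\beta$ on $\bdy\Om$ for all unit vectors $\xi$.
\end{enumerate}
It becomes admissible after a real linear change of $w$ if
\begin{enumerate}
\item[(d)] $h$ is sufficiently $\cont^2$-close to a given map $(h_1,0,\dots,0)$, with $h_1\in\cont^2(\overline\Om)$ arbitrary.
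\end{enumerate}
\end{prop}

The conclusions of Theorem~\ref{thm_main} are invariant under the changes in (d). Case (a) recovers the Bedford--Gaveau theorem over strongly convex domains. Case (d) includes spheres with hyperbolic and parabolic points. Case (b) contains the perturbations studied in \cite{GW}, so the analyticity assumption made there can be dropped. For $n\geq3$, some restriction on $h$ is needed, and the threshold $|y|=|x|$ in the definition of $\cN$ is the right one.

\begin{prop}\label{prop_sharp}
For every $n\geq3$ and $L>1$, there is a smooth graph $S$ over the unit sphere of $\C\times\R^{n-1}$, of slope at most $L$ and with only nondegenerate elliptic CR singularities, such that $\widehat S$ is not a graph.
\end{prop}

We make no claim about Conjecture~\ref{conj} for manifolds other than admissible graphs. We also do not show that the leaves in (2) are disks when $S$ has nonelliptic points.

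The proof has three ingredients. The first is a comparison of the hull with its own translates, as in the classical use of the bounded slope condition. It shows that no chord of $M$ comes near $\cN$. The comparison rests on a special case of S\l odkowski's theorem on products of local maximum sets (\cite{Sl86}), which we prove directly. The use of $Q$ on Lipschitz graphs goes back to H\"ormander--Wermer (\cite{HW68}).

The second ingredient produces disks. Near a point of $M\setminus S$, we construct a holomorphic function $Z$ such that the point lies in the hull of a subset of $\{|Z|=r\}$. The construction uses a variant of the Baouendi--Treves formula (\cite{BT81}) on a Lipschitz manifold. This places us among hulls of sets fibered over a circle (cf.\ \cite{AW85}). There, we couple two copies of a representing measure and find that the measure is carried by the boundary of a disk.

The third ingredient is an area bound, needed for (5). We follow the continuity method of \cite{BG83}, and must prevent the projection of a disk to the $z$-plane from overlapping itself. As in the planar theory (cf.\ \cite{Sh93}), we extend boundary values harmonically across the hole that would form. The sign argument available for scalar data is replaced by a Herglotz function built from $Q$.

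\subsection{Plan of the paper}
Section~\ref{sec_prelim} contains the facts on cones and hulls that we need. Parts (1) to (4) of Theorem~\ref{thm_main} are proved in Section~\ref{sec_lip}, and part (5) in Section~\ref{sec_smooth}. The two propositions are proved in Section~\ref{sec_ex}.

\section{Notation and other preliminaries}\label{sec_prelim}

\subsection{Notation and setup}
\begin{itemize}
\item $\Delta$ is the unit disk, and $\pi(z,x+iy)=(z,x)$.
\item $\sqrt u$ is the principal square root on $\C\setminus(-\infty,0)$.
\item $\sigma(u)=((|u|+\rea u)/2)^{1/2}$. This continuous function on $\C$ extends $\rea\sqrt u$, vanishes exactly on $(-\infty,0]$, and is nondecreasing in $\rea u$.
\item For $A\geq1$, we put $\Gamma_A=\{(z,w):|w|\leq A\,\sigma(Q(w)+A^2|z|^2)\}$.
\end{itemize}
We will often use the following elementary facts.
\begin{enumerate}
\item[(N1)] $\cN$ contains $\{0\}\times i\R^m$, and a nonzero vector of every complex line in $\{0\}\times\C^m$.
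\item[(N2)] If $(0,x+iy)\notin\cN$, then $(0,x+ity)\notin\cN$ for $0\leq t\leq1$.
\item[(N3)] If a compact subset of $\C$ misses $(-\infty,0)$, then so does its polynomially convex hull. On that hull, $\sqrt u$ is a uniform limit of polynomials, by Runge's theorem applied to $\sqrt{u+\eps}$.
\end{enumerate}

\begin{lemma}\label{lem_cone}
\begin{enumerate}
\item[(a)] $\Gamma_A$ is a closed cone meeting $\cN$ only at $0$. Every closed cone with this property lies in some $\Gamma_A$.
\item[(b)] On $\Gamma_A$ we have $|y|\leq C(|x|+|z|)$, where $C$ depends only on $A$ and $m$.
\item[(c)] If $\Gamma_A$ contains the complex line spanned by $(a,b)$, then $|b|\leq A^2|a|$.
\item[(d)] If $E$ is a compact subset of a slice $W=\{w:(\tau,w)\in\Gamma_A\}$, then $\widehat E\subset W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The open cones $\{|w|<A\sigma(Q(w)+A^2|z|^2)\}$ increase with $A$ and exhaust $\Cn\setminus\cN$. So (a) follows from the compactness of the unit sphere, as does (b), in view of (N1). For (c), apply the defining inequality to $\lambda(a,b)$, where $|\lambda|=1$ and $\lambda^2Q(b)\leq0$.

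For (d), let $u(w)=Q(w)+A^2|\tau|^2$. If $w\in W$ and $u(w)\leq0$, then $w=0$. Hence $u(E)$ misses $(-\infty,0)$. By (N3), the function $|w|-A\sigma(u(w))$ is a uniform limit on $\widehat E$ of plurisubharmonic functions on $\C^m$. It is nonpositive on $E$, hence on $\widehat E$.
\end{proof}

\subsection{On differences of hulls}
We recall two classical results; see also \cite{St07}.

\begin{thmx}[Rossi \cite{Ro60}; see \cite{Sl86} for this form]\label{thm_rossi}
Let $X\subset\Cn$ and $E\subset\widehat X$ be compact. A function that is plurisubharmonic near $E$ attains its maximum over $E$ either on $X$ or on the boundary of $E$ relative to $\widehat X$.
\end{thmx}

\begin{thmx}[Browder \cite{Br61}]\label{thm_browder}
If $K\subset\Cn$ is compact and polynomially convex, then $\check H^n(K;\C)=0$.
\end{thmx}

For $E_1,E_2\subset\C\times\C^m$, let
\[
E_1\ominus E_2=\{w-w':\ (z,w)\in E_1\text{ and }(z,w')\in E_2\text{ for some }z\}.
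\]

\begin{lemma}\label{lem_diff}
Let $X_1,X_2\subset\Cn$ be compact, with hulls $K_1,K_2$. Then $K_1\ominus K_2$ lies in the polynomially convex hull of $(X_1\ominus K_2)\cup(K_1\ominus X_2)$.
\end{lemma}

\begin{proof}
Let $P$ be a polynomial with $|P|<1$ on this union. It suffices to show that $|P|\leq1$ on $K_1\ominus K_2$. By compactness, $K_1$ has a neighborhood $N$ such that $|P|<1$ on $N\ominus X_2$. Consider the upper semicontinuous function
\[
\varphi(z,w)=\max\big(\{0\}\cup\{\log|P(w-w')|:(z,w')\in K_2\}\big).
\]
We claim that $\varphi$ is plurisubharmonic on $N$. On a complex line along which $z$ is constant, it is a supremum of subharmonic functions. Any other line has the form $w=az+b$. Let $D\subset\C$ be a closed disk over which this line lies in $N$. Let $g$ be a polynomial with $\varphi(z,az+b)\leq\rea g(z)$ on $\bdy D$. Then $\rea g\geq0$ on $D$. The plurisubharmonic function
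\[
(z,w')\mapsto\log|P(az+b-w')|-\rea g(z)
\]
is therefore nonpositive on $K_2\cap\{z\in\bdy D\}$ and on $X_2\cap\{z\in D\}$. By Theorem~\ref{thm_rossi}, it is nonpositive on $K_2\cap\{z\in D\}$. So $\varphi(z,az+b)\leq\rea g(z)$ on $D$, which proves the claim. Since $\varphi=0$ on $X_1$, Theorem~\ref{thm_rossi} gives $\varphi=0$ on $K_1$.
\end{proof}

\section{Proof of parts (1) to (4) in Theorem~\ref{thm_main}}\label{sec_lip}

Fix $A$ with $\Gamma_S\subset\Gamma_A$, and put $\Gamma=\{w:(0,w)\in\Gamma_A\}$. In this section, $c$ and $C$ are positive constants that depend only on $A$ and $m$, and may change from line to line.

\subsection{$M$ as a graph}\label{sub_graph}
Apply Lemma~\ref{lem_diff} to $S$ and its translate by $(\tau,0)$, for $\tau\in\C$. Since $M\subset\conv S$, both sets in the union lie in the slice of $\Gamma_A$ over $\tau$. Lemma~\ref{lem_cone}(d) now gives
\begin{equation}\label{eq_chord}
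p-q\in\Gamma_A\qquad\text{for all }p,q\in M.
\end{equation}
By Lemma~\ref{lem_cone}(b), $M$ is the graph of a $C$-Lipschitz map $H$ over $\pi(M)$.

Next, let $K'$ be the hull of the graph $S'$ of any continuous map on $\bdy\Om$. We claim that
\begin{equation}\label{eq_onto}
\pi(K')=\overline\Om.
\end{equation}
Convexity gives $\pi(K')\subset\overline\Om$. If some $a\in\Om$ were omitted, then $(\pi-a)/|\pi-a|$ would map $K'$ to the $n$-sphere, with degree $\pm1$ on $S'$. This contradicts Theorem~\ref{thm_browder}. Taking $S'=S$, we obtain (1).

Tangent vectors of a complex curve in $M$ are limits of rescaled chords. So, by \eqref{eq_chord} and Lemma~\ref{lem_cone}(c), every analytic disk $\zeta\mapsto(z(\zeta),w(\zeta))$ in $M$ satisfies
\begin{equation}\label{eq_grad}
|w'(\zeta)|\leq A^2|z'(\zeta)|.
\end{equation}

\subsection{Hulls of sets fibered over a circle}
Our disks come from the following lemma.

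\begin{lemma}\label{lem_couple}
Let $X\subset\{|Z|=r\}\times\C^N$ be compact, and let $(0,b)\in\widehat X$. Suppose there is a polynomial $q$ on $\C^N$, with $q(0)=0$, such that $q(v-v')\notin(-\infty,0]$ whenever $(Z,v)$ and $(Z,v')$ are distinct points of $X$. Then there is a bounded holomorphic map $F:\{|Z|<r\}\to\C^N$ such that $F(0)=b$, and $(Z,F(Z))\in X$ for almost every $Z$ with $|Z|=r$.
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on $X$ that represents evaluation of polynomials at $(0,b)$. Its projection to the circle annihilates $Z^k$ for all $k\geq1$, so it is normalized arc length $d\theta$. Disintegrate $\mu=\int\mu_Z\,d\theta$.

For a polynomial $g(Z,v)$, put $g^\flat(Z)=\int g\,d\mu_Z$. This function is bounded, has mean $g(0,b)$, and satisfies $\int Z^kg^\flat\,d\theta=0$ for $k\geq1$. So it is the boundary value of a bounded holomorphic function whose value at $0$ is $g(0,b)$. Hence
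\[
\int g_1^\flat g_2^\flat\,d\theta=g_1(0,b)\,g_2(0,b)
\]
for any two polynomials. This says that the measure $\nu=\int\mu_Z\otimes\mu_Z\,d\theta$, on triples $(Z,v,v')$, represents evaluation at $(0,b,b)$.

By (N3), $\int\sqrt{q(v-v')}\,d\nu=\sqrt{q(0)}=0$. The integrand has positive real part unless $v=v'$. So $v=v'$ holds $\nu$-almost everywhere, and almost every $\mu_Z$ is a point mass. Take $F=(v_1^\flat,\dots,v_N^\flat)$.
\end{proof}

\subsection{A holomorphic function that vanishes on a sphere}
We cannot apply Lemma~\ref{lem_couple} with $Z=z$, because the boundary of $M\cap\{|z|\leq r\}$ does not lie over the circle. We will take $Z=z/\psi(w)$ instead, where $\psi$ vanishes on a sphere in $M\cap\{z=0\}$.

Fix a point of $M\setminus S$. Condition \eqref{eq_chord} is invariant under translations and dilations, so we may assume that this point is $0$ and that
\begin{equation}\label{eq_norm}
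\{|z|\leq1,\ |x|\leq2\}\subset\Om.
\end{equation}
For $w=x+iy$ with $|x|\leq1$, put $d(w)=1-|x|$ and $e(w)=|y-H(0,x)|$.

\begin{lemma}\label{lem_psi}
There are $\delta>0$, depending only on $A$ and $m$, and a zero-free holomorphic function $\psi$ on $\cU=\{w:|x|<1,\ e(w)<\delta d(w)\}$, such that $\psi$ is $C$-Lipschitz, $|\psi|\leq Cd$, and $|\psi(0)|\geq c$.
\end{lemma}

\begin{proof}
\emph{Step 1: a kernel.} The function $\sigma(t^2+Q(u))$ is continuous and homogeneous of degree one on $\R\times\C^m$. It is positive on $\R\times\Gamma$ away from the origin. So there is an $\eps>0$ such that
\[
\sigma(1+Q(u))\geq c(1+|u|)\quad\text{whenever}\quad\dist(u,\Gamma)<\eps(1+|u|).
\]
On this open set, $k(u)=\exp(-\sqrt{1+Q(u)})$ is holomorphic, and $|k|+|\nabla k|\leq Ce^{-c|u|}$.

Let $Y=\{x'+iH(0,x'):|x'|\leq2\}$. This is a Lipschitz manifold whose chords lie in $\Gamma$. For a measurable $E\subset Y$ and $\lambda\geq1$, put
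\[
I_\lambda^E(w)=\int_E\lambda^mk(\lambda(w-w'))\,dw_1'\wedge\cdots\wedge dw_m'.
\]
Let $s_E(w)$ be the distance from $x$ to $\rea E$. Since $\dist(w-w',\Gamma)\leq e(w)$ for $w'\in Y$, the function $I^E_\lambda$ is holomorphic where $e<\eps(\lambda^{-1}+s_E)$. There, it satisfies
\begin{equation}\label{eq_tail}
|I^E_\lambda|+\lambda^{-1}|\nabla I^E_\lambda|\leq Ce^{-c\lambda s_E}.
\end{equation}

\emph{Step 2: its integral.} Let $\kappa=\int_{\R^m}k(\xi)\,d\xi>0$. We claim that
\begin{equation}\label{eq_one}
|I^Y_\lambda(w)-\kappa|\leq Ce^{-c\lambda}\qquad\text{if }|x|<1\text{ and }e(w)<\eps/\lambda.
\end{equation}
The derivatives of the integrand with respect to $w_j$ are exact forms in $w'$. So is its derivative with respect to $\lambda$, because
\[
\partial_\lambda\big(\lambda^mk(\lambda u)\big)=\lambda^{-1}\sum_j\partial_{u_j}\big(u_j\lambda^mk(\lambda u)\big).
\]
By Stokes' theorem, the corresponding derivatives of $I^Y_\lambda$ are integrals over $\{|x'|=2\}$, and so are $O(e^{-c\lambda})$. It is therefore enough to show that $I_\lambda^Y(w_0)\to\kappa$ as $\lambda\to\infty$, for one point $w_0\in Y$ with $|x_0|<1$.

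Choose $x_0$ to be a point of differentiability of $H(0,\cdot)$ and a Lebesgue point of its derivative. Put $B=I+iD_xH(0,x_0)$. Substituting $x'=x_0+\xi/\lambda$, we find that the limit is
\[
J(B)=\det B\int_{\R^m}k(B\xi)\,d\xi.
\]
The function $J$ is holomorphic on the open set of complex matrices $B$ such that $Q(B\xi)\notin(-\infty,0]$ for all real $\xi\neq0$. It equals $\kappa$ at real matrices near $I$, hence on the whole component of $I$. Our $B$ lies in this component, by (N2) and the inclusion $B\R^m\subset\Gamma$. This proves \eqref{eq_one}.

\emph{Step 3: summation.} Let $\Lambda\geq1$ be a constant to be chosen, and put $\delta=\eps/(4\Lambda)$. For $j\geq1$, define
\[
Y_j=Y\cap\{|x'|\geq1-2^{-j}\},\qquad\lambda_j=2^j\Lambda,\qquad\Phi_j=\kappa^{-1}I^{Y_j}_{\lambda_j}.
\]
Let $w\in\cU$ and $d=d(w)$. If $d\leq2^{1-j}$, then $e(w)<\eps/\lambda_j$. If $d>2^{1-j}$, then $s_{Y_j}(w)\geq d/2>e(w)/\eps$. So each $\Phi_j$ is holomorphic on $\cU$, and \eqref{eq_tail} gives
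\[
|\Phi_j|+\lambda_j^{-1}|\nabla\Phi_j|\leq C\exp(-c2^jd).
\]
If $d\leq2^{-j-1}$, then \eqref{eq_one}, together with \eqref{eq_tail} for $E=Y\setminus Y_j$, gives $|\Phi_j-1|\leq Ce^{-c\Lambda}$. Fix $\Lambda$ so that this bound is at most $1/2$. Then $\Phi=\sum_j\Phi_j$ is holomorphic on $\cU$, and
\[
\rea\Phi\geq\tfrac12\log_2(1/d)-C,\qquad|\nabla\Phi|\leq C/d,\qquad|\Phi(0)|\leq C.
\]
Hence $\psi=e^{-2\Phi}$ satisfies $|\psi|\leq Cd$, $|\nabla\psi|\leq C$ and $|\psi(0)|\geq c$. Finally, the map $(x,y)\mapsto(x,y-H(0,x))$ is bi-Lipschitz and takes $\cU$ onto a convex set. So $\psi$ is $C$-Lipschitz.
\end{proof}

\subsection{Existence of the lamination}

\begin{lemma}\label{lem_disk}
Under \eqref{eq_norm}, $M$ contains the graph of a holomorphic map $f:\{|z|<c\}\to\C^m$ with $f(0)=0$.
\end{lemma}

\begin{proof}
Put $Z=z/\psi(w)$ and
\[
M^*=\{(z,w)\in M:\ w\in\cU,\ |Z|\leq r\}.
\]
On $M^*$ we have $|z|\leq Crd(w)$ and $e(w)\leq C|z|$. Take $r$, depending only on $A$ and $m$, so small that $|z|\leq1$ and $e\leq\delta d/2$ on $M^*$. Then, for $t>0$, the set $M^*\cap\{d\geq t\}$ is compact and disjoint from $S$. Its boundary relative to $M$ lies in $\{|Z|=r\}\cup\{d=t\}$.

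Let $X\subset\C\times\C^m\times\C$ be the closure of the image of $M^*\cap\{|Z|=r\}$ under the map $(Z,w,\psi)$. Let $P$ be a polynomial and $\eta>0$. The plurisubharmonic function $|P(Z,w,\psi)||\psi|^\eta$ tends to $0$ on $M^*$ as $d\to0$. Applying Theorem~\ref{thm_rossi}, and letting first $t\to0$ and then $\eta\to0$, we get $|P(0,0,\psi(0))|\leq\max_X|P|$. Thus $(0,0,\psi(0))\in\widehat X$.

Extend $\psi$ continuously to $\overline{\cU}$. Each point of $X$ has the form $(Z,w,\psi(w))$, with $(Z\psi(w),w)\in M$. Take two such points with the same $Z$, and suppose that $Q(w-w')\leq0$. Then \eqref{eq_chord} gives
\[
|w-w'|\leq A^2r|\psi(w)-\psi(w')|\leq Cr|w-w'|.
\]
If $r$ was chosen small enough, the two points coincide. So Lemma~\ref{lem_couple} applies, with $q(w,\psi)=Q(w)$.

We obtain bounded holomorphic maps $F_1$ into $\C^m$ and $F_2$ into $\C$, with $F_1(0)=0$ and $F_2(0)=\psi(0)$. Almost all boundary values of the disk $Z\mapsto(ZF_2(Z),F_1(Z))$ lie in $M$. As $M$ is polynomially convex, the whole disk lies in $M$. Since $|F_2|\leq C$ and $|F_2(0)|\geq c$, Rouch\'e's theorem shows that $Z\mapsto ZF_2(Z)$ has a holomorphic inverse on $\{|z|<c\}$ that fixes $0$. Composing $F_1$ with this inverse gives $f$.
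\end{proof}

We can now prove (2). Let $(z_0,x_0)\in\Om$. By Lemma~\ref{lem_disk}, there is a disk $D$ centered at $z_0$ with the following property. For each $t$ near $x_0$, $M$ contains the graph of a holomorphic map $f_t:D\to\C^m$ with $f_t(z_0)=t+iH(z_0,t)$. By \eqref{eq_chord},
\[
A^{-1}|f_t-f_{t'}|\leq\sigma(Q(f_t-f_{t'}))\leq|f_t-f_{t'}|.
\]
For $t\neq t'$, the function $Q(f_t-f_{t'})$ omits $(-\infty,0)$ and is nonzero at $z_0$. By the open mapping theorem, it also omits $0$. So the middle term above is a positive harmonic function.

By Harnack's inequality, $|f_t-f_{t'}|$ is comparable to $|t-t'|$ on the concentric disk of half the radius. Together with \eqref{eq_grad}, this shows that $(z,t)\mapsto(z,f_t(z))$ is bi-Lipschitz there. By invariance of domain, its image is open in $M$.

\subsection{Uniqueness and stability}
By (1) and (2), $M$ has the properties listed in (3). Let $M'$ be another such manifold. Suppose that, for some polynomial $P$, the maximum of $|P|$ on $M'$ exceeds its maximum on $S$. Among the points where it is attained, choose one farthest from the origin. A nonconstant disk in $M'$ through that point violates the maximum principle. So $M'\subset M$. Since $S$ is null-homologous mod $2$ in $M'$, the set $\pi(M')$ cannot omit a point of $\Om$. Hence $M'=M$.

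For (4), let $\eps=\sup|h'-h|$, let $S'$ be the graph of $h'$, and let $K'$ be its hull. Each point of $S'$ is within $\eps$ of a point of $S$ with the same image under $\pi$. The same holds for $\conv S'$ and $\conv S$. So $S'\ominus M$ and $K'\ominus S$ lie within $\eps$ of $\Gamma$.

The closed cone $\{(\tau,w):\dist(w,\Gamma)\leq|\tau|\}$ meets $\cN$ only at $0$, so it lies in some $\Gamma_{A'}$. By Lemmas~\ref{lem_diff} and \ref{lem_cone}(d), $(\eps,w)\in\Gamma_{A'}$ for all $w\in K'\ominus M$. By Lemma~\ref{lem_cone}(b), points of $K'$ and $M$ with the same image under $\pi$ are at most $C\eps$ apart. In view of \eqref{eq_onto}, this proves (4).

\section{Proof of (5) in Theorem~\ref{thm_main}}\label{sec_smooth}

We now work under the hypotheses of (5), and write $\Sigma$ for the set of CR singularities of $S$. Let $\rho(z,x)$ be a strongly convex defining function of $\Om$. As a function on $\Cn$, it is strictly plurisubharmonic.

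For $p\in S$, let $\cT_p$ be the closure of $\{t(q-p):t>0,\ q\in\conv S\}$. This is a \emph{convex} cone, and
\begin{equation}\label{eq_T}
T_pS\subset\cT_p\subset\Gamma_A,\qquad d\rho\leq0\ \text{ on }\cT_p.
\end{equation}
Let $u:\overline\Delta\to\Cn$ be a nonconstant analytic disk attached to $S$ and smooth up to the boundary. It lies in $M$, and $\rho\circ u<0$ on $\Delta$. By Hopf's lemma, its inward normal derivative $\mathbf n$ at a boundary point $p$ satisfies
\begin{equation}\label{eq_hopf}
\mathbf n\in\cT_p\cap iT_pS,\qquad d\rho(\mathbf n)<0.
\end{equation}
By \eqref{eq_grad}, it follows that $z\circ u$ is an immersion along $\bdy\Delta$.

A \emph{regular disk} is the graph of a map $f\in\hol(G)\cap\cont^\infty(\overline G)$ over $\overline G$, where $G\subset\C$ is a smoothly bounded Jordan domain and the boundary of the graph lies in $S\setminus\Sigma$. By \eqref{eq_grad}, regular disks have uniformly bounded area. We will show that they foliate $M\setminus\Sigma$.

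We use the following remark twice. Suppose that a smooth $(n+1)$-manifold with boundary is immersed in $M$, with its boundary going into $S$ and its interior into $M\setminus S$. Its tangent spaces lie in $\Gamma_A$, so $\pi$ maps it locally diffeomorphically onto a relatively open subset of $\overline\Om$. On that subset, $H$ is smooth.

\subsection{Near the set of CR singularities}

\begin{lemma}\label{lem_nonempty}
$\Sigma$ is nonempty.
\end{lemma}

\begin{proof}
For $0\leq t\leq1$, pull back $dz\wedge dw_1\wedge\cdots\wedge dw_m$ to $\bdy\Om$ by the graph map of $th$, and divide by the volume form. This gives a function $\kappa_t:\bdy\Om\to\C$, and the zeros of $\kappa_1$ correspond to $\Sigma$.

Let $\gamma\subset\bdy\Om$ be the closed curve along which the unit normal has the form $(e^{i\theta},0)$. There, the tangent space of $\bdy\Om$ is $ie^{i\theta}\R\times\R^m$, and so $\kappa_t=\pm ie^{i\theta}\det(I+itD_xh)$. This determinant does not vanish, by \eqref{eq_T}, (N1) and (N2). Hence $\kappa_1$ has the same winding number along $\gamma$ as $\kappa_0$, namely $\pm1$. Since $\bdy\Om$ is simply connected, $\kappa_1$ has a zero.
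\end{proof}

We need the local theory in the following form.

\begin{thmx}[Bishop \cite{Bi65}, Kenig--Webster \cite{KW84}, Huang \cite{Hu98}]\label{thm_local}
Let $p$ be a nondegenerate elliptic point of a smooth $n$-manifold $S\subset\Cn$ with CR singular set $\Sigma$. There is a smooth $(n+1)$-manifold with boundary, $M_p$, whose boundary is a neighborhood of $p$ in $S$. The set $M_p\setminus\Sigma$ is foliated by embedded analytic disks that are smooth up to the boundary and attached to $S\setminus\Sigma$. The disks through points tending to $p$ shrink to $p$. After translation and dilation, they converge in $\cont^1$ to an ellipse in the complex tangent line of $S$ at $p$.
\end{thmx}

In our case, the complex tangent line at $p$ is a graph over the $z$-axis, by \eqref{eq_T} and (N1). So the disks near $p$ are regular. By the remark above, $M$ agrees with $M_p$ near $p$, and $H$ is smooth near $\pi(p)$.

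\subsection{Deformations of regular disks}

\begin{lemma}\label{lem_open}
Each regular disk has a neighborhood in $M$ that is smoothly foliated by regular disks, and $H$ is smooth on the projection of this neighborhood. Two regular disks that meet are equal.
\end{lemma}

\begin{proof}
Let the disk be the graph of $f$ over $\overline G$. Trivialize its normal bundle by $(a,b)\mapsto b-f'(z)a$. For $z\in\bdy G$ and $p=(z,f(z))$, let $L_z\subset\C^m$ be the image of $T_pS$. This is a real $m$-plane. If $v\in L_z$, then $(0,v)\in T_pS+\R\mathbf n$, so one of $\pm(0,v)$ lies in $\cT_p$. Hence $L_z\subset\Gamma$.

By (N1), $L_z$ is a totally real graph over $\R^m$. By (N2), the loop $z\mapsto L_z$ contracts to $\R^m$ through totally real planes. So the linear Riemann--Hilbert problem
\begin{equation}\label{eq_RH}
\bar\partial v=0\ \text{ on }G,\qquad v(z)\in L_z\ \text{ on }\bdy G
\end{equation}
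has Maslov index $0$ and Fredholm index $m$.

We claim that a solution $v\not\equiv0$ has no zeros in $\overline G$. By Lemma~\ref{lem_cone}(d), $v(\overline G)\subset\Gamma$. As in the proof of (2), $\sigma(Q(v))$ is then a positive harmonic function on $G$ that is comparable to $|v|$. This excludes interior zeros. If $v(z_0)=0$ with $z_0\in\bdy G$, then $v'(z_0)\neq0$ by Hopf's lemma. The closed cone $\Gamma=-\Gamma$ then contains the complex line spanned by $v'(z_0)$, contrary to (N1). This proves the claim.

Evaluation at a boundary point now shows that the solutions of \eqref{eq_RH} form a space of dimension at most $m$. So the dimension is exactly $m$, and the cokernel is zero. The corresponding problem for the tangent bundle of the disk has Maslov index $2$, and also has zero cokernel. Thus the linearization of the problem of attaching disks to $S$ is surjective.

By the implicit function theorem (see \cite{Gl94} or \cite{MS12}), nearby attached disks form a smooth manifold whose tangent space is the kernel of the linearization. We obtain a smooth family $u_t:\overline\Delta\to M$, for small $t\in\R^m$, such that $u_0$ parametrizes the given disk and the normal variations at $t=0$ are all the solutions of \eqref{eq_RH}. These disks are regular for small $t$. By the claim, $(\zeta,t)\mapsto u_t(\zeta)$ is an embedding for small $t$. The first assertion follows from the remark preceding Lemma~\ref{lem_nonempty}.

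By (N1), a tangent space of $M$ contains only one complex line. So a regular disk that meets the given one is tangent to the foliation near a common point, and shares an open piece with the given disk. The interiors of both are irreducible closed analytic curves in $\{\rho<0\}$. Hence they are equal.
\end{proof}

\subsection{Limits of regular disks}
The next two lemmas exclude the two ways in which regular disks could degenerate. In both, the disks are nonconstant, attached to $S$, and smooth up to the boundary.

\begin{lemma}\label{lem_node}
If two disks $u_1,u_2$ have a common boundary point, then $z(u_1(\Delta))$ meets $z(u_2(\Delta))$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathbf n_1,\mathbf n_2$ be the inward normal derivatives at the common point $p$. Their $z$-components must have opposite directions. After positive rescaling, $\mathbf n_1+\mathbf n_2=(0,v)$. By \eqref{eq_hopf}, $v\neq0$, $(0,v)\in\cT_p$ and $(0,iv)\in T_pS$. As $\cT_p$ is convex, it contains $(0,\lambda v)$ whenever $\rea\lambda\geq0$. So $\Gamma$ contains a complex line, contrary to (N1).
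\end{proof}

\begin{lemma}\label{lem_hole}
If $z\circ u$ is injective on $\Delta$, then it is injective on $\overline\Delta$.
\end{lemma}

\begin{proof}
Put $G=z(u(\Delta))$, and suppose that $z\circ u$ identifies two points of $\overline\Delta$. Both lie on $\bdy\Delta$, since otherwise injectivity would fail on $\Delta$.

\emph{Step 1: a hole.} Let $\zeta_0\in\bdy\Delta$ maximize $\rea(z\circ u)$. It is not identified with another point, because the inner normals at the two points would agree. Consider the arcs of $\bdy\Delta\setminus\{\zeta_0\}$ whose endpoints are distinct and identified. As $z\circ u$ is an immersion along $\bdy\Delta$, there is a shortest such arc $\alpha$. Its image is a Jordan curve, smooth except at the image $z_*$ of the endpoints. This curve misses $G$, and $z(u(\zeta_0))$ lies outside it. So the domain $D$ that it bounds is disjoint from $G$.

Let $\phi$ map the upper half-plane conformally onto $D$, with $\phi(\infty)=z_*$. It extends smoothly to $\R$, with $\phi'\neq0$. Parametrize the image under $u$ of the interior of $\alpha$ by $t\mapsto p(t)=(\phi(t),\omega(t))$, $t\in\R$. Then $\omega$ is smooth and $\omega'\in L^1(\R)$. The endpoints of $u(\alpha)$ lie in $S$ over the same point $z_*$, so
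\begin{equation}\label{eq_jump}
b:=\int_\R\omega'(t)\,dt\in\Gamma.
\end{equation}

\emph{Step 2: the harmonic extension.} Let $P$ be the Poisson integral of $\omega$. Then $(\phi,P)$ is the Poisson integral of $p$, so it takes values in $\conv S$. Its inward normal derivative $(i\phi'(t),\partial_\nu P(t))$ therefore lies in $\cT_{p(t)}$. Since $G$ lies on the other side of $\bdy D$, the inward normal of the disk $u$ at $p(t)$ is a positive multiple of $(-i\phi'(t),-i\omega'(t))$. Adding the two vectors, and using \eqref{eq_T} and \eqref{eq_hopf}, we find that
\begin{equation}\label{eq_V}
V(t):=\partial_\nu P(t)-i\omega'(t)\in\Gamma\setminus\{0\}\qquad(t\in\R).
\end{equation}
On the other hand, $V=-2i\,\partial P/\partial\bar\zeta$ on $\R$. Differentiating the Poisson formula and integrating by parts shows that $V$ extends holomorphically to the lower half-plane as
\[
V(\lambda)=\frac1\pi\int_\R\frac{\omega'(s)}{s-\lambda}\,ds.
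\]
(In this proof, $\pi$ is the number.) In particular, $|V(\lambda)|\leq\|\omega'\|_{L^1}/|\ima\lambda|$. By dominated convergence,
\begin{equation}\label{eq_asym}
r^2Q(V(-ir))\longrightarrow-Q(b)/\pi^2\qquad(r\to\infty).
\end{equation}

\emph{Step 3: a Herglotz function.} Fix $\eta>0$. The maximal function $\sup_{r>0}|V(t-ir)|$ of the Cauchy transform of an $L^1$ function is in weak $L^1$. So it is at most $\eta$ outside a set of finite measure. We can therefore exhaust the lower half-plane by rectangles with one side on $\R$ and with $|V|\leq\eta$ on the other three sides.

By \eqref{eq_V}, $Q(V)$ omits the ray $(-\infty,-\eta^2)$ on the boundary of each rectangle, and hence inside it. Letting $\eta\to0$, we see that $Q(V)$ omits $(-\infty,0)$. It is not identically zero, so it omits $0$ as well.

Thus $g=\sqrt{Q(V)}$ has positive real part in the lower half-plane, and $r|g(-ir)|$ is bounded. By the Nevanlinna representation, $g$ is, up to a factor $i$, the Cauchy transform of a nonzero finite positive measure, and $rg(-ir)$ tends to the mass of this measure. So the limit in \eqref{eq_asym} is a positive number. This means that $Q(b)<0$, which contradicts \eqref{eq_jump}.
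\end{proof}

\subsection{The foliation and the envelope of holomorphy}
Let $W\subset M\setminus\Sigma$ be the union of the regular disks. It is nonempty by Lemma~\ref{lem_nonempty} and Theorem~\ref{thm_local}, and it is open by Lemma~\ref{lem_open}.

To see that $W$ is closed in $M\setminus\Sigma$, let $p_j\to p\in M\setminus\Sigma$, with $p_j$ on a regular disk $D_j$. The disks $D_j$ stay away from $\Sigma$. Otherwise, by Lemma~\ref{lem_open}, a subsequence would consist of disks from Theorem~\ref{thm_local} shrinking to a point of $\Sigma$. So their boundaries lie in a compact part of the totally real manifold $S\setminus\Sigma$. In particular, their diameters are bounded below. Their areas are bounded above.

We apply Gromov's compactness theorem for totally real boundary conditions (\cite{IS02}, \cite{FZ15}). As $\Cn$ contains no holomorphic spheres, a subsequence converges to a connected union of nonconstant disks $u_1,\dots,u_k$, joined at boundary points. These disks are smooth up to the boundary and attached to $S\setminus\Sigma$, and their union contains $p$. On compact subsets of $\Delta$, they are uniform limits of parametrizations of mutually disjoint pieces of $D_j$.

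Now $z$ is injective on each $D_j$, and no $z\circ u_l$ is constant, by \eqref{eq_grad}. By Hurwitz's theorem, the maps $z\circ u_l$ are injective on $\Delta$ and have disjoint images there. Lemma~\ref{lem_node} gives $k=1$, and Lemma~\ref{lem_hole} shows that $u_1$ parametrizes a regular disk. So $p\in W$.

Since $M\setminus\Sigma$ is connected, $W=M\setminus\Sigma$. By Lemma~\ref{lem_open} and Theorem~\ref{thm_local}, $H\in\cont^\infty(\overline\Om)$ and the regular disks foliate $M\setminus\Sigma$.

It remains to show that the restriction $\hol(M)\to\hol(S)$ is bijective. It is injective because $M$ is connected and $S$ has totally real points. For surjectivity, let $N$ be a connected neighborhood of $S$, and let $\widetilde N\to\Cn$ be its envelope of holomorphy, which is a Stein Riemann domain. Say that a regular disk \emph{lifts} if the inclusion of its boundary in $N\subset\widetilde N$ extends to a continuous lift of the disk. Such a lift is unique.

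Every lift lies in the holomorphic hull of $S$ in $\widetilde N$, which is compact. So there is an $\eta>0$ such that any regular disk that is uniformly $\eta$-close to a disk that lifts also lifts, with a nearby lift. The disks near $\Sigma$ lie in $N$, so they lift. As $M\setminus\Sigma$ is connected, all regular disks lift, and we obtain a continuous section of $\widetilde N$ over $M$. It extends to a holomorphic section over a neighborhood of $M$. Hence every function in $\hol(N)$ defines an element of $\hol(M)$ with the same germ along $S$. This completes the proof of Theorem~\ref{thm_main}.

\section{Proofs of Propositions~\ref{prop_crit} and \ref{prop_sharp}}\label{sec_ex}

\subsection{Admissible graphs}
Let $\nu$ be the outer unit normal of $\bdy\Om$. By Blaschke's rolling theorem, $|a'-a|^2\leq2R\,\nu(a)\cdot(a-a')$ for $a,a'\in\bdy\Om$. By Taylor's formula, the inequality
\[
|y'-h(a)-Dh(a)(a'-a)|\leq\beta\,\nu(a)\cdot(a-a')
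\]
holds when $y'=h(a')$. It is a convex condition on $(a',y')$, so it holds on all of $\conv S$. Consequently, for each $(0,\xi+i\eta)\in\Gamma_S$, there is an $a\in\bdy\Om$ with
\begin{equation}\label{eq_crit}
|\eta-D_xh(a)\xi|\leq\beta|\xi|.
\end{equation}
In particular, $\xi=0$ forces $\eta=0$. This settles (a), since $\cN=\{0\}\times i\R$ when $n=2$. If $\xi\neq0$, then \eqref{eq_crit} gives $|\eta|<|\xi|$ in case (b), and $\xi\cdot\eta>0$ in case (c).

In case (d), apply the same estimate to each component of $h$. We get $|\eta_1|\leq C|\xi|$ and $|\eta_j|\leq\eps|\xi|$ for $j\geq2$, where $C$ depends on $h_1$ and $\eps$ is as small as we like. Multiplying $w_2,\dots,w_m$ by a constant $T>C$ replaces $Q$ by $Q_T(w)=w_1^2+T^2\sum_{j\geq2}w_j^2$. Suppose first that $\eps=0$ and $|\xi|=1$. If $Q_T(\xi+i\eta)$ is real, then $\xi_1\eta_1=0$, and in either case $Q_T(\xi+i\eta)>0$. By compactness, $Q_T(\xi+i\eta)\notin(-\infty,0]$ for small $\eps$ too. This proves Proposition~\ref{prop_crit}.

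\subsection{Sharpness of the constant}
Fix $1<s<s'<L$. For $t\in\C$, define an affine holomorphic map $F_t:\C\to\C^m$ by
\[
w_1+iw_2=(1+s^2)t+2s\bar tz,\qquad w_1-iw_2=(1-s^2)\bar t,\qquad w_j=0\ \ (j>2).
\]
Its real and imaginary parts are given by
\begin{equation}\label{eq_Ft}
x_1+ix_2=t+s\bar tz,\qquad y_1+iy_2=-i(s^2t+s\bar tz).
\end{equation}
For $|z|>1/s$, the map $t\mapsto t+s\bar tz$ is invertible. So there is a real matrix $B(z)$, smooth in $z$ and zero outside its upper left $2\times2$ block, such that $\ima F_t(z)=B(z)\rea F_t(z)$ for all $t$. When $|z|=1$, this block acts on $\xi=x_1+ix_2$ by $\xi\mapsto-isz\bar\xi$. So it is symmetric and has norm $s$. Multiplying by a cutoff that equals $1$ near $|z|=1$, we may assume that $B$ is smooth on $\C$ and that $\|B\|\leq s'$.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $\eps>0$, put
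\[
\chi(x)=\chi_0\big(\eps\log(|x|/\eps^2)\big),\qquad g(x)=\chi(x)x,\qquad h(z,x)=B(z)g(x).
\]
Then $g$ is supported in $\{|x|\leq\eps^2\}$, and $|\nabla\chi|+|D^2g|\leq C\eps/|x|$. Here and below, $C$ is independent of $\eps$. Let $S$ be the graph of $h$ over the unit sphere.

\emph{The CR singularities.} Where $|x|>\eps^2$, $S$ coincides with the round sphere, whose CR singularities are nondegenerate and elliptic. Where $|x|\leq\eps^2$, the tangent space of $S$ is within $O(\eps)$ of the product of the line $iz\R$ with the graph of the symmetric matrix $\chi(x)B(z/|z|)$. These products form a compact family of totally real planes. So $S$ has no other CR singularities if $\eps$ is small.

\emph{The slope.} For $a=(z,x)$ and $a'=(z',x')$ in the unit sphere, the remainder $E=h(a')-h(a)-Dh(a)(a'-a)$ equals
\begin{align*}
&B(z)\big[g(x')-g(x)-Dg(x)(x'-x)\big]+\big[B(z')-B(z)\big]\big[g(x')-g(x)\big]\\
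&\qquad+\big[B(z')-B(z)-DB(z)(z'-z)\big]g(x).
\end{align*}
We claim that
\begin{equation}\label{eq_rem}
|x||E|\leq C\eps|a'-a|^2.
\end{equation}
For the third term, this follows from $|g|\leq\eps^2$. For the second, it is enough that $|x||g(x')-g(x)|\leq C\eps|x'-x|$. This is clear if $|x|\leq\eps$. If $|x|>\eps$, then $g(x)=0$, and $g(x')\neq0$ implies $|x|\leq2|x'-x|$, so it holds again. For the first term, use Taylor's formula if $|x'-x|\leq|x|/2$. Otherwise, the bracket equals $(\chi(x')-\chi(x))x'-(\nabla\chi(x)\cdot(x'-x))x$, whose norm is at most
\[
C\eps\big(|x'|\,\big|\log(|x'|/|x|)\big|+|x'-x|\big)\leq C\eps|x'-x|^2/|x|.
\]
This proves \eqref{eq_rem}.

Let $p\in S$ lie over $a$, and let $q\in\conv S$, with $q-p=(\tau,\xi+i\eta)$. Write $q$ as an average of points of $S$, lying over points $a'$. The average of $|a'-a|^2=2a\cdot(a-a')$ is at most $2|x||\xi|+2|\tau|$. Combining this with \eqref{eq_rem}, the bound $|E|\leq C_\eps|a'-a|^2$ and the bound $\|D_xh\|\leq s'+C\eps$, we get
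\[
|\eta|\leq(s'+C\eps)|\xi|+C_\eps'|\tau|.
\]
So $S$ has slope at most $L$ if $\eps$ is small.

\emph{The hull.} Fix such an $\eps$. For small $t$, the domain $G_t=\{z:|z|^2+|t+s\bar tz|^2<1\}$ is close to $\Delta$, and the graph of $F_t$ over $\bdy G_t$ lies in $S$. So the graph of $F_t$ over $G_t$ lies in $\widehat S$. Take a small $t\neq0$, and put $z_t=-t/(s\bar t)$. As $|z_t|=1/s$, this point lies in $G_t\cap G_0$. By \eqref{eq_Ft}, $F_t(z_t)$ is purely imaginary and nonzero, while $F_0(z_t)=0$. Thus $\widehat S$ has two points over $(z_t,0)$. This proves Proposition~\ref{prop_sharp}.

\end{document}
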